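\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\F}{{\bf F}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}

\title{Stable bundles on fibred surfaces\\ and Manin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
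\maketitle

\begin{abstract}
Let $\Sigma$ be a smooth curve of genus at least 2 over a global function field of odd characteristic, and let $\cN$ be the moduli space of rank 2 stable bundles on $\Sigma$ with fixed determinant of odd degree. We prove Manin's conjecture for $\cN$, with Peyre's constant and equidistribution. In genus 2 this counts the rational points on an intersection of two quadrics in $\PP^5$.
\end{abstract}

\section{Introduction}

Let $B$ be a smooth, projective, geometrically connected curve over $\F_q$, with $q$ odd, and let $F$ be its function field. Let $\Sigma$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over $F$, and let $\Lambda_0$ be a line bundle of odd degree on $\Sigma$.

Denote by $\cN$ the moduli space of rank 2 stable bundles on $\Sigma$ with determinant $\Lambda_0$. It is a Fano variety of dimension $3g-3$. Its anticanonical bundle is the square of the ample generator $\Theta$ of its Picard group \cite{R,Ho}. An adelic metric on $\Theta$ determines a height $h\colon\cN(F)\to\Z$ and a Tamagawa measure $\tau$ on $\prod_v\cN(F_v)$.

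Let $\Omega\subset\cN(F)$ be the set of bundles $E$ having a line subbundle $M$, defined over $F$, with $\deg E-2\deg M\le g-1$. This set is thin, and for odd $g$ it is not Zariski dense.

The conjecture of Manin \cite{FMT,BM}, as refined by Peyre \cite{P1,P2}, predicts the following result:

\begin{maintheorem}\label{main}
For every open and closed subset $U$ of $\prod_v\cN(F_v)$,
$$\#\{x\in(\cN(F)\cap U)\setminus\Omega: h(x)=d\}=(\tau(U)+o(1))\,q^{2d}\qquad(d\to\infty).$$
\end{maintheorem}

(The normalisations of $h$ and $\tau$ are in Section \ref{defs}. There is no hypothesis on the size of $q$, on the reduction of $\Sigma$, or on its Mordell--Weil group.)

For $g=2$ the variety $\cN$ is a smooth intersection of two quadrics in $\PP^5$ \cite{DR}, and $\Omega$ is the set of points on its $F$--rational lines. The circle method over $\F_q(t)$ treats pairs of quadrics in at least nine variables \cite{V}; here there are six. Other known cases of the conjecture over function fields include flag varieties \cite{P2}, toric varieties \cite{Bo}, hypersurfaces of low degree \cite{BV}, and, for large $q$, split quartic del Pezzo surfaces (see \cite{DLTT} and the survey \cite{Ta}). For a constant complex curve, Castravet \cite{C} described the components of the space of rational curves on $\cN$. Sheaves on ruled surfaces were counted in \cite{Y,Mo}, using the ruling.

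Our starting point is the dictionary used by Owens \cite{O} in his proof of Donaldson's conjecture on instantons over a cylinder. It describes a bundle on the product of a curve with $\PP^1$ by a map from $\PP^1$ to the moduli space, together with data at the unstable fibres. We use this dictionary on a regular model $S\to B$ of $\Sigma$, which may be a surface of general type. The height becomes the instanton charge (compare \cite{Ga}), and Theorem \ref{main} becomes an analogue on $S$ of the count of bundles on a curve in \cite{HN}.

The proof has four steps. First we express the Tamagawa measure through local spaces of extensions, like those of \cite{Be,Th}, and reduce to counting bundles on $S$.

Next we twist the bundles so that they have large degree on the fibres, and count them together with a section. Serre's construction and Poisson summation turn this count into a sum of zeta functions of curves on $S$. The Riemann hypothesis for curves controls each term except for its poles, and the individual polar contributions are exponentially larger than the answer. The key point is that they need not be computed. A Bogomolov inequality forces a long initial segment of the generating series to vanish, and this shows that the polar contributions cancel.

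The third step shows that bundles with more sections than expected are negligible, even when weighted by their number of sections. Finally we remove the bundles with unstable fibres by elementary modifications.

\section{Definitions and notation}\label{defs}

Let $\gamma$ be the genus of $B$. For a place $v$ write $F_v,\cO_v,\kappa_v$ for the completion, its ring of integers and the residue field. Put $d_v=[\kappa_v:\F_q]$ and $q_v=q^{d_v}$. We write $\zeta_Y(u)$ for the zeta function of a variety $Y$ over $\F_q$, and $\zeta_B^*=\lim_{u\to1/q}(1-qu)\zeta_B(u)$.

Fix a smooth projective surface $\pi\colon S\to B$ with generic fibre $\Sigma$. Let $K$ be its canonical class, and $f$ the pullback of a divisor of degree one on $B$. Lengths and intersection numbers on $S$ are taken over $\F_q$. A place is \emph{good} if the fibre $S_v$ is smooth.

Since $\Lambda_0$ has odd degree, $\cN$ is a fine moduli space. At a good place it has a smooth projective model with tangent spaces $H^1(\End_0E)$. An adelic metric on $\Theta$ is a family of continuous norms with values in $q_v^{\Z}$, almost all of which come from these models. For nonzero $\theta\in\Theta_x$, the height is given by $q^{-h(x)}=\prod_v\|\theta\|_v$. The induced metric on $\Theta^2$ gives measures $\tau_v$ on $\cN(F_v)$, with $\vol\cO_v=1$. For almost all $v$, by \cite{HN},
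\begin{equation}\label{local}
\tau_v(\cN(F_v))=q_v^{3-3g}\#\cN(\kappa_v)=1+q_v^{-1}+O(q_v^{-3/2}).
\end{equation}
Following \cite{P2} we set
$$\tau=q^{(1-\gamma)(3g-3)}\,\zeta_B^*\prod_v(1-q_v^{-1})\tau_v .$$

Let $V$ be the set of places of degree at most $R$, and put $\eta=q^{-R/2}$. We take $R$ large. In particular $V$ contains the bad places, the places where the metric does not come from the model, and a good place $v_0$. Constants implied by $O(\eta)$ depend only on $\pi$.

Fix a very ample divisor $H$ such that $H-K$ is effective and $|H|$ has two members without common component. For a divisor $D$ put
$$a(D)=D\cdot f,\qquad m(D)=D\cdot H/f\cdot H .$$
A class orthogonal to $f$ has nonpositive square. Applying this to combinations of $D$ with $H$ and with $K$ gives, for $a(D)>0$,
\begin{equation}\label{hodge}
D^2\le2a(D)m(D),\qquad K\cdot D\ge\frac{(g-1)D^2}{a(D)}+\frac{a(D)K^2}{4g-4}.
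\end{equation}
The first inequality also holds for $a(D)=0$. Suppose $D$ is effective. Then $\pi_*\cO(D)$ has rank at most $a(D)+1$, and it has no sections after a twist of degree less than $-m(D)$. Thus
\begin{equation}\label{hzero}
h^0(D)\le(a(D)+1)(m(D)+O(1)).
\end{equation}
Also $D\cdot D'=O(m(D))$ for each fixed $D'$. So the number of effective classes in $\Pic S$ with $m(D)\le N$ grows at most polynomially in $N$.

For closed $Y\subset S$, the finite subschemes $Z\subset S$ supported on $Y$ satisfy \cite{Go}
\begin{equation}\label{hilb}
\sum_Zu^{\len Z}=\prod_{j\ge0}\zeta_Y(q^ju^{j+1}).
\end{equation}
In particular $S$ has $O(q^{2n})$ subschemes of length $n$.

The \emph{charge} of a rank 2 sheaf $E$ on $S$ is $k=c_2-c_1^2/4$. By Riemann--Roch,
\begin{equation}\label{rr}
\chi(E)=\tfrac14c_1^2-\tfrac12K\cdot c_1-k+2\chi(\cO_S),
\end{equation}
and $-\chi(\End_0E)=4k-3\chi(\cO_S)$ if $E$ is locally free.

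\section{Stable bundles on $\Sigma$}

In this section we record what is needed about $\Omega$ and about the measures $\tau_v$.

\begin{lemma}\label{thin}
The set $\Omega$ is thin. It is contained in open and closed subsets of $\prod_v\cN(F_v)$ of arbitrarily small measure.
\end{lemma}

\begin{proof}
Fix an odd $s>0$. The stable extensions of $\Lambda_0M^{-1}$ by $M$, with $\deg\Lambda_0-2\deg M=s$, form an open subset of a $\PP^{s+g-2}$--bundle over a Picard variety of $\Sigma$. This has dimension $2g-2+s$, so it does not dominate $\cN$ if $s<g-1$. For $s=g-1$ its map to $\cN$ has degree $2^g$. (This is Segre's count \cite{LN}. It is an instance of Porteous' formula, valid in any characteristic.) So the map is separable, and $\Omega$ is thin.

The proof of \cite[Theorem 3.6.2]{Se}, which uses the Lang--Weil estimate and applies to separable covers over $F$, gives $c>0$ and infinitely many $v$ such that the reduction of $\Omega$ misses a proportion $c$ of $\cN(\kappa_v)$. The second statement follows because $\tau$ is a product measure.
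\end{proof}

We identify moduli spaces whose determinants differ by a square. Fix a place $v$. Let $E_0$ be a vector bundle on $S_{\cO_v}$ whose generic fibre is a point of $\cN(F_v)$, and let $\Lambda=\det E_0$. Suppose that $H^1(E_0)=0$, that $H^0(S_v,\Lambda^{-1})=0$, and that $E_0$ has a nowhere vanishing section.

The $\cO_v$--module $\Xi=H^1(S_{\cO_v},\Lambda^{-1})$ is free. It parametrises extensions $0\to\cO\to E_\xi\to\Lambda\to0$, and $E_0=E_{\xi_0}$ for some $\xi_0$. A nowhere vanishing section of $E_\xi$ has a class in $\Xi$, well defined up to $\cO_v^\times$. We give free $\cO_v$--modules their Haar probability measure.

\begin{lemma}\label{fubini}
Let $W\subset\Xi$ be compact, open, $\cO_v^\times$--invariant, and contained in a sufficiently small neighbourhood of $\cO_v^\times\xi_0$.
\begin{enumerate}
\item[(a)] Passing to the generic fibre gives an open map $\Phi\colon W\to\cN(F_v)$. The bundle $E_\xi$ depends only on $\Phi(\xi)$, and is isomorphic to $E_0$ on $S_v$.
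\item[(b)] The lattices $\det R\Gamma(\End_0E_\xi)^{-1}$ define a continuous metric on the anticanonical bundle over $\Phi(W)$. Let $\tau'_v$ be its measure.
\item[(c)] For $x=\Phi(\xi)$, let $\varphi_v(x)$ be the measure of the set of nowhere vanishing sections of $E_\xi$ with class in $W$. Then $\varphi_v$ is positive and locally constant, and $\vol W=\int\varphi_v\,d\tau_v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stability is open, and on $S_v$ the bundle $E_\xi$ depends only on the reduction of $\xi$. Suppose $\xi_i,\xi_i'\to\xi_0$ and $\Phi(\xi_i)=\Phi(\xi'_i)$. Scale an isomorphism of generic fibres to a primitive element of $\Hom(E_{\xi_i},E_{\xi_i'})$. This module is the kernel of a matrix over $\cO_v$ depending continuously on $(\xi_i,\xi_i')$. By compactness a subsequence of our homomorphisms converges to a primitive endomorphism of $E_0$, which is a unit scalar. So they are eventually isomorphisms. Thus $E_\xi$ depends only on $\Phi(\xi)$.

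Evaluation on the given section yields $0\to\Lambda^{-1}\to\End_0E_\xi\to E_\xi\to0$, and hence
$$0\to H^0(E_\xi)\to\Xi\to H^1(\End_0E_\xi)\to0 .$$
Over $F_v$ the second map is the derivative of $\Phi$. The first is, up to sign, the derivative of the map sending a section to its class. So $\Phi$ is a submersion, and the lattice in (b) is $\det\Xi\otimes\det H^0(E_\xi)^{-1}$. This proves (a) and (b).

By Fubini's theorem $\vol W$ is the integral against $\tau_v'$ of the volumes of the fibres of $\Phi$, which are locally constant. A point of a fibre is a section together with an isomorphism $\det E_\xi\cong\Lambda$, modulo scalar automorphisms. There are two square classes in $\cO_v^\times$, so the fibre consists of two copies of the set in (c) modulo $\pm1$. Its volume is $\varphi_v(x)$.
\end{proof}

Now take a point of $\prod_{v\in V}\cN(F_v)$. Extend the corresponding bundles to vector bundles on the schemes $S_{\cO_v}$, choosing the one at $v_0$ to be stable on $S_{v_0}$ \cite{La}. Extend $\Lambda_0$ to a line bundle $\Lambda_1$ on $S$ which agrees with their determinants.

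After twisting by $\cO(rH)$, for suitable arbitrarily large $r$, the hypotheses of Lemma \ref{fubini} hold at every $v\in V$. Only the nowhere vanishing section needs comment, and by Serre vanishing it suffices to find it on the reduced union of the fibres over $V$. There, take a section $s_1$ of some twist and a form $p_0$, both with finitely many zeros. Take a section $s_2$ of a higher twist, generically independent of $s_1$ and nonzero at these zeros. For large $N$, the section $p_0^Ns_1+ps_2$ vanishes nowhere if the form $p$ has suitably prescribed values at finitely many points.

Choose sets $W_v$ as in the lemma. We may replace them by the preimages of compact open sets $U_v\subset\Phi(W_v)$ on which $\varphi_v$, and the ratio of the metric in (b) to the given metric, are constant.

\begin{definition}
A set $U=\prod_{v\in V}U_v\times\prod_{v\notin V}\cN(F_v)$ obtained in this way is a \emph{box}. We require $r$ to be large in terms of $\Lambda_1$, as specified in Section \ref{ext}.
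\end{definition}

By compactness, an open and closed set defined by conditions at $V$ is a finite disjoint union of boxes. Until the final proof we fix a box $U$, and write
$$W=\prod_{v\in V}W_v,\quad\varphi=\prod_{v\in V}\varphi_v,\quad a=a(\Lambda_1+2rH),\quad\rho=a+2-2g .$$
Choose an effective divisor $T$ with support $V$ such that $W$ is a union of cosets modulo $T$, and let $S_T=\pi^{-1}(T)$. The sets of sections in Lemma \ref{fubini}(c) are then also unions of cosets modulo $T$.

\section{Stable bundles on $S$}

We now translate the count of rational points into a count of bundles.

\begin{definition}
A \emph{model} is a rank 2 vector bundle $E$ on $S$ with determinant $\Lambda_1+2rH+\pi^*\cM$ for some $\cM\in\Pic B$, whose restriction to $S_{\cO_v}$ is one of the bundles $E_\xi$, $\xi\in W_v$, for each $v\in V$. It is \emph{minimal} if it is stable on $S_v$ for all $v\notin V$.
\end{definition}

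A model determines a point $x(E)\in\cN(F)\cap U$, and its automorphism group is $\F_q^\times$. By Langton's theorem \cite{La} and Lemma \ref{fubini}(a), each point of $\cN(F)\cap U$ has a minimal model, unique up to twisting by $\Pic B$. Let $N(k)$ be the number of such points outside $\Omega$ whose minimal model has charge $k$. As $a$ is odd, the numerically possible values of $4k$ form a class modulo 2, and $k$ determines the parity of $\deg\cM$. We consider only these $k$. Put
$$c_U=q^{-3\chi(\cO_S)}\,\zeta_B^*\prod_{v\in V}(1-q_v^{-1})\tau_v'(U_v).$$

Use the metrics of Lemma \ref{fubini}(b) at the places of $V$. Riemann--Roch on $B$ shows that a point with minimal model $E$ then has anticanonical height $-\chi(\End_0E)-(1-\gamma)(3g-3)$. Rescaling a local metric multiplies the measure, and divides the exponential height, by the same constant. So on $U$ the height is $d=2k+\text{const}$, and by \eqref{local}
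\begin{equation}\label{constant}
c_Uq^{4k}=(1+O(\eta))\,\tau(U)q^{2d}.
\end{equation}

\begin{lemma}\label{bog}
There is a constant $c_0$ such that $k\ge-c_0$ for every rank 2 torsion-free sheaf $E$ on $S$ which is stable on $\Sigma$ and has determinant in $\Lambda_1+2\Pic S+\pi^*\Pic B$.
\end{lemma}

\begin{proof}
Twist so that $\det E\in\Lambda_1+\pi^*\Pic B$. Faltings \cite{F} showed that every semistable bundle on a curve over an algebraically closed field has vanishing cohomology after tensoring with some nonzero bundle. This condition is open. Pushing forward from a finite extension of $F$, we obtain finitely many vector bundles $G_i$ on $S$ such that, for any $E$, some $E\otimes G_i$ has no cohomology on $\Sigma$. Then $\pi_*(E\otimes G_i)=0$ and $R^1\pi_*(E\otimes G_i)$ is torsion, so $\chi(E\otimes G_i)\le0$. By Riemann--Roch this number is $-k\operatorname{rk}G_i$ plus a constant. The constant does not depend on the multiple of $f$ in $c_1(E)$, because the Euler characteristic on $\Sigma$ is zero.
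\end{proof}

Let $\ell(E)$ be the length of $R^1\pi_*E$. For a model this sheaf is supported outside $V$, and for a minimal model it is zero.

\begin{lemma}\label{hecke}
There are numbers $w_j\ge0$, for $j\in\frac12\Z_{>0}$, with $\sum w_j=O(\eta)$ and the following property. If the minimal model of $x$ has charge $k$, then the sum of $q^{\ell(E)}$ over the models of $x$ of charge $k+j$, up to twist, is at most $w_jq^{4j}$. All nonminimal models of $x$ occur in these sums.
\end{lemma}

\begin{proof}
Suppose $E$ is unstable on $S_v$. Its destabilising quotient $Q$ has degree $(a-s)/2$ over $\kappa_v$, with $s>0$ odd. The charge of $E^-=\ker(E\to Q)$ is smaller by $sd_v/2$, and $E$ is determined by the line subbundle $Q\subset E^-|_{S_v}$. Also $\ell(E)\le\ell(E^-)+d_vh^1(Q)$. Here $h^1(Q)=0$ if $s<a-4g$, and $h^1(Q)\le s/2$ otherwise. Repeating these modifications leads to the minimal model \cite{La}.

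We claim that a rank 2 bundle $G$ of degree $a$ on $S_v$ has $O(q_v^s)$ line subbundles $Q$ of degree $(a-s)/2$. Let $M\subset G$ have maximal degree $(a-s_0)/2$. If $Q\ne M$, the map $Q\to G/M$ vanishes on a divisor of degree $(s+s_0)/2$. Given this divisor there are at most $\#\Hom(Q,M)$ choices for $Q$. This is at most $q_v^{(s-s_0)/2}$ unless $Q\cong M$. In that case it is $q_v$, but the divisor lies in a fixed linear system with $O(q_v^{s-1})$ members. The claim follows.

If $G$ is stable and $s=1$, there are only $O(1)$ subbundles. Indeed $s_0=1$, and the divisor is a point. The extension class of $G$ is a nonzero functional on the sections of a line bundle of degree $2g-1$. A lift exists only if the point is a common zero of the sections in its kernel, and the lift is then unique.

Give each modification the weight $q_v^{h^1(Q)-2s}$. The modifications of any bundle have total weight $O(q_v^{-1})$, and those of a bundle stable on $S_v$ have total weight $O(q_v^{-2})$. These bounds hold term by term, uniformly in the bundle. So the nonempty chains at $v$ have total weight $O(q_v^{-2})$, and $\prod_{v\notin V}(1+O(q_v^{-2}))-1=O(\eta)$.
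\end{proof}

\section{From stable bundles to extensions}\label{ext}

In this section we count bundles together with a section.

Put $y=k/a$. From now on, constants implied by $O(\cdot)$, other than in $O(\eta)$, may depend on $\Lambda_1$ but not on $a$ or $k$. We will use finitely many inequalities which hold when $a$ is large in terms of these constants; this is the requirement on $r$ in the definition of a box. The symbols $o(\cdot)$ and $\ll$ refer to $k\to\infty$ with all other data fixed. Note that $O(y)$ absorbs $o(k)$.

Fix $\cM$, of degree $\mu$ with $y\le\mu\le3y$. Put $\Lambda=\Lambda_1+2rH+\pi^*\cM$, and let $\chi$ be the Euler characteristic of the models of charge $k$ with this determinant. Then $m(\Lambda)=\mu+o(k)$, $K\cdot\Lambda=O(y)$, and
\begin{equation}\label{numerics}
\chi=\tfrac12\rho\mu-k+o(k),\qquad\Lambda\cdot D=a\,m(D)+\mu\,a(D)+O(m(D))
\end{equation}
for effective $D$. In particular $a\mu=2k+2\chi+O(y)$. We assume that $\chi\le2y$.

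Let $D$ be an effective class with $a(D)<a/2$, and put
$$\Lambda_D=\Lambda-2D,\qquad L=K+\Lambda_D,\qquad n=k+\tfrac14\Lambda_D^2 .$$
An \emph{extension of type $D$} is a subscheme $Z$ of length $n$ together with a class
$$\xi\in\Ext^1(I_Z\Lambda_D,\cO)=H^1(I_ZL)^* .$$
For a model $E$, the extensions of type $D$ with middle term $E(-D)$ are equal in number to the sections of $E(-D)$ with finitely many zeros. (The $q-1$ identifications of the determinant cancel the $q-1$ automorphisms.) Removing the divisorial zeros of a section gives
\begin{equation}\label{sections}
q^{h^0(E)}-1=\sum_D\#|D|\cdot\#\{\text{extensions of type $D$ with middle term }E(-D)\}.
\end{equation}
Since $n\ge0$, \eqref{hodge} shows that only classes with $m(D)=O(k)$ occur. There are $q^{o(k)}$ of these, and $n=O(k)$ for each. Two exponents will recur:
\begin{align*}
\alpha(D)&=3n-\chi(L)=3k+\tfrac14\Lambda_D^2-\tfrac12K\cdot\Lambda_D-\chi(\cO_S)\\
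&=4k+\chi-D\cdot(\Lambda-D-K)-3\chi(\cO_S),\\
\beta(D)&=2n-\chi(L)=2k-\tfrac12K\cdot\Lambda_D-\chi(\cO_S).
\end{align*}

Write $Z=Z_0\sqcup Z_1$. Here $Z_1$ is the part of $Z$ over those places $v\notin V$ over which $Z$ is a single reduced $\kappa_v$--point. Put $n_i=\len Z_i$.

\begin{lemma}\label{rankin}
{\rm(a)} A curve $\Gamma\subset S$ with $m(\Gamma)=O(k)$ has at most $q^{j+o(k)}$ subschemes of length $j=O(k)$.

{\rm(b)} The number of possible $Z_0$ of length $n_0$ is $\ll q^{7n_0/4}$. The sum of $q^{-2n_0}$ over nonempty $Z_0$ disjoint from $S_T$ is $O(\eta)$.
\end{lemma}

\begin{proof}
We have $\#\Gamma(\F_{q^i})\ll\min(kq^i,q^{2i})$. So for fixed $\epsilon>0$ the logarithm of \eqref{hilb}, with $Y=\Gamma$ and $u=q^{-1-\epsilon}$, is $o(k)$. This gives (a).

For $Y=S_v$ the series \eqref{hilb} converges when $|u|<1/q$. For good $v$ its terms of degree at least $2d_v$ sum to $O(q_v^{-3/2})$ at $u=q^{-7/4}$, and to $O(q_v^{-2})$ at $u=q^{-2}$. Taking the product over $v$ gives (b).
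\end{proof}

As $H^2(I_ZL)=0$, there are $q^{n-\chi(L)+h^0(I_ZL)}$ classes $\xi$ for each $Z$. We sum over $Z$, count pairs consisting of $Z$ and a section of $I_ZL$, and apply Lemma \ref{rankin}(a). The result is
\begin{equation}\label{crude}
\#\{\text{extensions of type }D\}\le q^{\alpha(D)+o(k)}+q^{\beta(D)+h^0(L)+o(k)},
\end{equation}
where the second term is absent if $h^0(L)=0$. The next proposition gives a power saving in the second term once the extensions are required to be stable on one fibre.

For each $Z_0$, choose a set $\cW(Z_0)$ of classes in $\Ext^1_{S_T}(I_{Z_0}\Lambda_D|_{S_T},\cO_{S_T})$ whose middle terms restrict to stable vector bundles on $S_{v_0}$. Let $w(Z_0)$ be its density in this group. Let $c(Z_0,j)$ be the coefficient of $t^j$ in
$$\prod_{v\notin V\cup\pi(Z_0)}\bigl(1+(q_v-1)\#S_v(\kappa_v)\,t^{d_v}\bigr).$$

\begin{proposition}\label{key}
Suppose $\Lambda_D^2\ge3k$. Consider the extensions of type $D$ which have $n_0\le k/2$, are locally free along $Z_1$, and restrict into $\cW(Z_0)$. For large $k$ their number differs from
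$$\sum_{n_0\le k/2}\ \sum_{Z_0}w(Z_0)\,q^{n_0-\chi(L)}\,c(Z_0,n-n_0)$$
by at most $q^{79k/20}$.
\end{proposition}

\begin{proof}
Fix $Z_0$, and let $G(t)=\sum G_jt^j$ count the extensions of the stated kind with $n_1=j$. Here $\Lambda_D$ is fixed and $j$, and hence the charge, is allowed to vary. Their middle terms are stable on $\Sigma$. By Lemma \ref{bog},
\begin{equation}\label{vanish}
G_j=0\quad\text{for}\quad j<\nu:=\tfrac14\Lambda_D^2-c_0-n_0 .
\end{equation}
Note that $\nu\ge k/4-c_0$. By \eqref{hodge} we also have $m(D)\le\mu/2+o(k)$.

\emph{Poisson summation.} Put $A=H^0(I_{Z_0}L(T))$ and $\cG=I_{Z_0}L(T)|_{S_T}$. Consider
$$0\to I_ZL\to I_{Z_0}L(T)\to\cG\oplus L|_{Z_1}\to0 .$$
Dualising the connecting map sends $\xi$ to a pair $(\xi_T,\xi_1)\in H^0(\cG)^*\oplus H^0(L|_{Z_1})^*$. By Serre duality on $S_T$, the class $\xi_T$ is the restricted extension. The middle term is locally free along $Z_1$ if and only if each component of $\xi_1$ is nonzero.

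The pairs which occur are those annihilating $A$. Each has $q^{h^1(I_{Z_0}L(T))-h^1(\cG)}$ preimages. So, for a nontrivial character $\psi$ of $\F_q$, the number of $\xi$ over any given pair is
$$q^{n_0-\chi(L)-h^0(\cG)}\sum_{\sigma\in A}\psi(\xi_T(\sigma)+\xi_1(\sigma)).$$
Summing over $\xi_T$, $Z_1$ and $\xi_1$ gives
$$G(t)=q^{n_0-\chi(L)}\sum_{\sigma\in A}\widehat w(\sigma)P_\sigma(t),\qquad|\widehat w(\sigma)|\le1,\quad\widehat w(0)=w(Z_0),$$
where
$$P_\sigma(t)=\prod_{v\notin V\cup\pi(Z_0)}\bigl(1+(q_vN_v(\sigma)-\#S_v(\kappa_v))\,t^{d_v}\bigr)$$
and $N_v(\sigma)$ is the number of zeros of $\sigma$ in $S_v(\kappa_v)$. Write $G=G^0+G^1$, where $G^0$ is the term $\sigma=0$. This term gives the sum in the statement, and $G^0_j\ll q^{n_0-\chi(L)+3j}$.

\emph{The terms $\sigma\ne0$.} Let $b=a(L)$ and $Q(t)=(1-(q^2t)^{b!})^b$. We claim that $QP_\sigma$ is holomorphic on the disc $|t|\le q^{-7/4}$, and bounded there by $q^{O(y)}$.

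Put $u=qt$, so that $|u|\le q^{-3/4}$. Let $\Gamma$ be the reduced union of the horizontal components of $\operatorname{div}\sigma$, and let $\Gamma_i$ be the normalisations of these components. Their degrees over $B$ sum to at most $b$. We have $m(\operatorname{div}\sigma)=O(y)$. By adjunction and \eqref{hodge}, the genera of the $\Gamma_i$ and the total degree of the singular points of $\Gamma$ are $O(k)$.

Call $v$ exceptional if it lies in $V\cup\pi(Z_0)$, lies under a singular point of $\Gamma$, or has $S_v\subset\operatorname{div}\sigma$. For any other $v$, the number $N_v(\sigma)$ counts the $\kappa_v$--points of the $\Gamma_i$ over $v$. Since $\#S_v(\kappa_v)=q_v+O(q_v^{1/2})$, the Euler factor at $v$ of
$$P_\sigma(t)\,\zeta_B(u)\prod_i\zeta_{\Gamma_i}(u)^{-1}$$
then differs from 1 by $\ll q_v^{-5/4}$.

The exceptional places have total degree $O(k)$. Their factors differ from 1 by $\ll q_v^{-3/4}$, and contribute $q^{o(k)}$. The only caveat is that a fibre contained in $\operatorname{div}\sigma$ contributes a further $q_v^{O(1)}$, and such fibres have total degree $O(y)$. So the displayed product is holomorphic and bounded by $q^{O(y)}$.

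By Weil's theorem $\zeta_B(u)^{-1}$ is holomorphic on the disc, and $Q$ clears the poles of the $\zeta_{\Gamma_i}$. It remains to bound their numerators. The $j$th power sum of the Frobenius eigenvalues on $H^1$ of $\Gamma_i$ is $\ll kq^{j/2}$ by Weil's theorem. It is also $\ll q^j$, because $\Gamma_i$ has bounded degree over $B$. So the logarithm of the numerator is
$$\ll\sum_{j\ge1}\min(q^{j/4},kq^{-j/4})\ll\sqrt k .$$
This proves the claim.

\emph{Cancellation of the poles.} Let $J=QG^1$. By the claim and Cauchy's estimate,
$$|J_j|\le q^{n_0-\chi(L)+O(y)}(\#A-1)\,q^{7j/4}.$$
For $j<\nu$, however, \eqref{vanish} shows that $J_j$ is the coefficient of $t^j$ in $-QG^0$. Hence $J_j\ll q^{n_0-\chi(L)+3j}$ in that range. The $i$th coefficient of $1/Q$ is $\ll(i+1)^bq^{2i}$. We use the second bound on $J_j$ for $j<\nu$ and the first for $j\ge\nu$. Then $G^1=J/Q$ satisfies
$$|G^1_{n_1}|\le q^{2n_1+n_0-\chi(L)+O(y)}\bigl(q^{\nu}+(\#A-1)\,q^{-\nu/4}\bigr).$$

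Put $n_1=n-n_0$ and sum over $Z_0$. By Lemma \ref{rankin}(b) the first term contributes at most $q^{\alpha(D)-k+O(y)}$. By Lemma \ref{rankin}(a), the sum of $\#A-1$ over $Z_0$ of length $n_0$ is at most $q^{h^0(L(T))+n_0+o(k)}$. So the second term contributes at most $q^{\beta(D)+h^0(L(T))-k/16+O(y)}$. Finally \eqref{hodge}, \eqref{hzero} and \eqref{numerics} give
$$\alpha(D)\le4k+O(y),\quad\beta(D)=2k+O(y),\quad h^0(L(T))\le2k+O(y).$$
The total is at most $q^{4k-k/16+O(y)}$, which is less than $q^{79k/20}$ for large $a$.
\end{proof}

\begin{corollary}\label{asym}
Suppose $\Lambda_D^2\ge3k$ and $k$ is large.
\begin{enumerate}
\item[(a)] The number of extensions of type $D$ with $n_0\le k/2$ which come from models is $\ll q^{\alpha(D)}+q^{79k/20}$.
\item[(b)] Let $D=\pi^*\fa$, and put $M_\fa=\varphi\,c_U\,q^{4k+\chi-\rho\deg\fa}$. Consider the locally free extensions of type $D$ with $Z\cap S_T=\emptyset$ and with class in $W$ over $V$. Those with $n_0\le k/2$ number at most $(1+O(\eta))M_\fa+q^{79k/20}$. Those with $n_0=0$ number at least $(1-O(\eta))M_\fa-q^{79k/20}$.
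\end{enumerate}
\end{corollary}

\begin{proof}
The series defining $c(\emptyset,j)$ is $\zeta_B(q^2t)$ times an Euler product which converges absolutely for $|t|<q^{-5/2}$. So $q^{-3j}c(\emptyset,j)$ converges to
$$(1+O(\eta))\,\zeta_B^*\prod_{v\in V}(1-q_v^{-1}).$$
Also $0\le c(Z_0,j)\le c(\emptyset,j)$. Apply Proposition \ref{key}, Lemma \ref{rankin}(b) and dominated convergence. In (b) the density is $\vol W=\varphi\prod_{v\in V}\tau_v'(U_v)$, by Lemma \ref{fubini}(c).
\end{proof}

\section{Some estimates for special bundles}

In this section we show that bundles with unexpected sections may be ignored.

Choose $\mu$ so that $\chi=y+o(k)$. Choose effective divisors $\fa',\fa''$ on $B$ such that the twists $E'=E(-\pi^*\fa')$ and $E''=E(-\pi^*\fa'')$ have Euler characteristics
$$1\le\chi'=o(k),\qquad\chi''=-Cy+o(k).$$
The constant $C$ is fixed below, before $a$ is chosen. The results of Section \ref{ext} apply to each of the three twists, with parameters $\mu,\mu',\mu''$ which are all $2y(1+O(1/a))$. Stability on $\Sigma$ gives $H^2=0$ for every twist of a model that occurs below.

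\begin{definition}
A model is \emph{special} if $H^0(E'')\ne0$, and \emph{ordinary} otherwise. It is \emph{regular} if $H^1(B,\pi_*E(-T))=0$.
\end{definition}

We begin with three inequalities, valid for each of the three twists.

\begin{lemma}\label{ineq}
Let $D$ be effective with $a(D)<a/2$ and $n\ge0$.
\begin{enumerate}
\item[(a)] If $a(\Lambda_D)\ge g$, then $\alpha(D)\le\max(4k-2k/g,\ 3k+\Lambda_D^2/4)+o(k)$.
\item[(b)] If $m(D)\le0.9\mu$, then $\alpha(D)+h^0(D)\le4k+\chi+o(k)$.
\item[(c)] If $h^0(L)>0$, then $\beta(D)+h^0(L)+h^0(D)\le4k+2\chi+O(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{hodge},
$$\alpha(D)\le3k+\Lambda_D^2\Bigl(\frac14-\frac{g-1}{2a(\Lambda_D)}\Bigr)+o(k).$$
As $\Lambda_D^2\ge-4k$, this gives (a).

Put $j=a(D)$ and $b=m(D)$. By \eqref{hodge}, \eqref{hzero} and \eqref{numerics},
$$D\cdot(\Lambda-D-K)-h^0(D)\ge ab+\mu j-3jb-O(b)-o(k).$$
Apart from $o(k)$, the right side is linear in $j$. It is nonnegative at $j=0$. At $j=a/2$ it is $a(\mu-b)/2-O(b)$, which is nonnegative for $b\le0.9\mu$. This gives (b).

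If $h^0(L)>0$ then $b\le\mu/2+o(k)$, so $\beta(D)=2k+O(y)$. By \eqref{hzero},
$$h^0(L)+h^0(D)\le a(\mu-2b)+ab+O(y)\le a\mu+O(y).$$
This gives (c).
\end{proof}

\begin{proposition}\label{special}
For a suitable $C$ and large $k$ the following hold.
\begin{enumerate}
\item[(a)] At most $q^{4k-y}$ special models have $x(E)\notin\Omega$.
\item[(b)] The sum of $q^{h^0(E'')}$, over the special models $E$ having a section with finitely many zeros, is at most $q^{4k+\chi''+o(k)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply \eqref{sections} and \eqref{crude} to $E''$. The constants implied by $O(y)$ in the following estimates do not depend on $C$.

If $x(E)\notin\Omega$, only classes with $a(\Lambda_D)\ge g$ occur. By \eqref{hodge}, $\Lambda_D^2\le2a\mu''+o(k)=4k+4\chi''+O(y)$. By Lemma \ref{ineq}(a) and (c), the exponents in \eqref{crude} are at most $\max(4k-2k/g,\ 4k+\chi'')+O(y)$. This proves (a) for large $C$.

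For (b), the classes with $m(D)\le0.9\mu''$ contribute at most
$$q^{4k+\chi''+o(k)}+q^{4k+2\chi''+O(y)}$$
by Lemma \ref{ineq}(b) and (c). For large $C$ the second term is smaller than the first.

Suppose $m(D)>0.9\mu''$, so that $h^0(L)=0$. Let $s$ be a section of $E$, and $s''$ a section of $E''(-D)$, both with finitely many zeros. Then $s\wedge s''\ne0$, since otherwise $s''/s$ would be a section of $\cO(-\pi^*\fa''-D)$. The zero scheme $Z$ of $s''$ lies on the divisor $\Gamma$ of $s\wedge s''$. The class of $\Gamma$ is determined by $D$, and
$$0\le m(\Gamma)=\tfrac12(\mu+\mu'')-m(D)+o(k)\le\mu/5 .$$
So \eqref{hzero} gives $h^0(\Gamma)\le2k/5+O(y)$ and $h^0(D)\le k+O(y)$. For each $\Gamma$ there are at most $q^{n+o(k)}$ choices of $Z$, and for each $Z$ there are $q^{n-\chi(L)}$ choices of $\xi$. As $\beta(D)=2k+O(y)$, these classes contribute at most $q^{17k/5+O(y)}$.
\end{proof}

We now fix $C$, and allow later constants to depend on it.

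\begin{lemma}\label{ordinary}
An ordinary model has $h^0(E)=O(y)$ and $h^0(E(K))=O(y)$. For each of the three twists, at most $q^{\alpha(D)+O(y)}$ extensions of type $D$ come from ordinary models. At most $q^{\alpha(D)-k/8+O(y)}$ of these have $n_0>k/2$.
\end{lemma}

\begin{proof}
Since $\pi_*E$ has rank $\rho$, we have $h^0(E)\le\rho\deg\fa''=\chi-\chi''=O(y)$. Two members of $|H|$ without common component define an ideal sheaf $I$ of finite colength, and an exact sequence
$$0\to E(K-2H)\to E(K-H)^{\oplus2}\to I\otimes E(K)\to0 .$$
Thus $h^1(E(K))\le h^1(I\otimes E(K))\le2h^1(E(K-H))$. Now $h^0(E(K-H))\le h^0(E)$, and both $E(K-H)$ and $E(K)$ have Euler characteristic $O(y)$. Hence $h^0(E(K))=O(y)$.

If $Z$ occurs in an extension coming from an ordinary model $E$, then $h^0(I_ZL)\le h^0(E(K))+h^1(K)=O(y)$. So $Z$ carries at most $q^{n-\chi(L)+O(y)}$ classes. There are $O(q^{2n})$ subschemes $Z$. By Lemma \ref{rankin}(b), the number with $n_0>k/2$ is $\ll q^{2n-k/8}$.
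\end{proof}

\begin{proposition}\label{moment}
The sum of $q^{h^0(E')}$ over the ordinary models with $x(E)\notin\Omega$ is at most $q^{4k+o(k)}$.
\end{proposition}

\begin{proof}
As $h^0(E')\ge\chi'\ge1$, it is enough to bound the sum of \eqref{sections} for $E'$. Every class $D$ which occurs has $\#|D|\le q^{h^0(E)}=q^{O(y)}$. If $\Lambda_D^2<3k$, Lemmas \ref{ineq}(a) and \ref{ordinary} bound its contribution by $q^{4k-\min(2k/g,\,k/4)+O(y)}$.

If $\Lambda_D^2\ge3k$, then $m(D)\le\mu'/2+o(k)$. By Corollary \ref{asym}(a) and Lemma \ref{ordinary}, the contribution is
$$\ll q^{\alpha(D)+h^0(D)}+q^{79k/20+O(y)}.$$
Now use Lemma \ref{ineq}(b).
\end{proof}

\begin{proposition}\label{irregular}
Consider the irregular models with $x(E)\notin\Omega$ which either are ordinary or have a section with finitely many zeros. The sum of $q^{h^0(E)}$ over these models is $o(q^{4k+\chi})$.
\end{proposition}

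\begin{proof}
Let $G=\pi_*E(-T)$. By irregularity $G^\vee\otimes\omega_B$ has an effective line subbundle. Twisting by an effective divisor $\fa$ increases $h^0$ of this subbundle by at least $\deg\fa-\gamma$, and so does the same for $G^\vee\otimes\omega_B$. By Serre duality and Riemann--Roch,
$$h^0(E)\le h^0(E(-\pi^*\fa))+(\rho-1)\deg\fa+o(k).$$
For ordinary $E$ take $\fa=\fa'$ and use Proposition \ref{moment}. For special $E$ take $\fa=\fa''$ and use Proposition \ref{special}(b). In both cases the sum is at most $q^{4k+\chi-\deg\fa+o(k)}$. This suffices, because $\deg\fa\ge k/(2a\rho)$ for large $k$.
\end{proof}

\section{From extensions to rational points}

We can now estimate $N(k)$ and complete the proof of Theorem \ref{main}.

There are $\#\Pic^0B$ choices of $\cM$ of degree $\mu$. Each twist class of models of charge $k$ has exactly $\#\Pic^0B$ members with $\deg\cM=\mu$. So a count of twist classes is the average over $\cM$ of the corresponding count of models. All of our estimates are uniform in $\cM$.

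Call a section of a model \emph{admissible} if it vanishes nowhere on $S_T$ and its classes over $V$ lie in $W$. If $E$ is regular, then $h^0(E)=\chi+\ell(E)$ and $H^0(E)\to H^0(E|_{S_T})$ is onto. Thus
\begin{equation}\label{adm}
\text{a regular model has exactly }\varphi\,q^{\chi+\ell(E)}\text{ admissible sections.}
\end{equation}

\begin{proposition}\label{upper}
For large $k$ we have $N(k)\le(1+O(\eta))\,c_Uq^{4k}$.
\end{proposition}

\begin{proof}
By Propositions \ref{special}(a) and \ref{irregular}, only $o(q^{4k})$ models with $x(E)\notin\Omega$ are special or irregular. Each of the remaining minimal models has $\varphi q^\chi$ admissible sections.

The divisorial zeros of such a section miss $S_T$. So they form a divisor $\pi^*\fa$, with $\fa$ supported outside $V$. As $E$ is ordinary, $\deg\fa\le\deg\fa''+\gamma$. Hence there are $q^{O(y)}$ possible $\fa$, and each has $\Lambda_{\pi^*\fa}^2\ge3k$.

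Dividing the section by $\fa$ gives an extension of the kind in Corollary \ref{asym}(b). By that corollary and Lemma \ref{ordinary}, the total number of these sections is at most
$$(1+O(\eta))\,\varphi c_Uq^{4k+\chi}\sum_\fa q^{-\rho\deg\fa}+q^{79k/20+O(y)}.$$
The sum over $\fa$ is $1+O(\eta)$. Divide by $\varphi q^\chi$ and average over $\cM$.
\end{proof}

\begin{proposition}\label{lower}
If $U\cap\Omega=\emptyset$, then $N(k)\ge(1-O(\eta))\,c_Uq^{4k}$ for large $k$.
\end{proposition}

\begin{proof}
By Corollary \ref{asym}(b) with $\fa=0$, there are at least $(1-O(\eta))\varphi c_Uq^{4k+\chi}$ pairs consisting of a model and an admissible section with finitely many zeros. All these models have $x(E)\notin\Omega$. By Proposition \ref{irregular}, the irregular ones account for $o(q^{4k+\chi})$ pairs.

Apply \eqref{adm} to the regular ones and average over $\cM$. Lemma \ref{hecke} then gives
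$$(1-O(\eta))\,c_Uq^{4k}\le N(k)+\sum_{j>0}w_jq^{4j}N(k-j).$$
By Proposition \ref{upper} and Lemma \ref{bog}, $q^{-4k}N(k)$ is bounded, and its upper limit is at most $(1+O(\eta))c_U$. By dominated convergence, the last sum is at most $O(\eta)c_Uq^{4k}$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U$ be open and closed, and let $\epsilon>0$. By Lemma \ref{thin} there is an open and closed $U'\subset U$, disjoint from $\Omega$, with $\tau(U\setminus U')<\epsilon$. Take $R$ so large that both sets are defined by conditions at $V$, and divide $U'$ and $U\setminus U'$ into boxes.

On each box the relation $d=2k+\text{const}$ maps the possible charges onto a coset of $\Z$. This coset is $\Z$ whenever the box contains a rational point. In particular this holds for the boxes in $U'$, by Proposition \ref{lower}.

Add the estimates of Propositions \ref{upper} and \ref{lower} over the boxes, and use \eqref{constant}. For large $d$, the number of points in Theorem \ref{main}, divided by $q^{2d}$, lies between $(1-O(\eta))(\tau(U)-\epsilon)$ and $(1+O(\eta))\tau(U)$. Now let $R\to\infty$, and then $\epsilon\to0$.
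\end{proof}

\begin{remark}
An exceptional set is needed. If $\Sigma$ has a line bundle $M$ of degree $(\deg\Lambda_0-1)/2$, the extensions of $\Lambda_0M^{-1}$ by $M$ give a linear $\PP^{g-1}$ in $\cN$. Its points lie in $\Omega$, and the number of them of height $d$ has order $q^{gd}$.
\end{remark}

\begin{remark}
Take $B=\PP^1$ with $\Sigma$ and $\Lambda_0$ constant, so that $S$ is a product ruled surface as in \cite{O}, and let $\cN_0$ be the moduli space over $\F_q$. Theorem \ref{main} says that the number of maps $\PP^1\to\cN_0$ of degree $d$ not in $\Omega$ is asymptotic to
$$\frac{q^{2d+3g-3}}{1-q^{-1}}\prod_v(1-q_v^{-1})\frac{\#\cN_0(\kappa_v)}{q_v^{3g-3}} .$$
\end{remark}

\begin{remark}
We have not obtained an explicit error term, and we have not treated characteristic 2 or higher rank. Rank 2 is used in an essential way in Proposition \ref{key}, where each frequency $\sigma$ is a single section and so defines a curve.
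\end{remark}

\end{document}
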